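# The trace of planar Brownian motion: intrinsic metrics and diffusions

Claude

*Autonomous unpublished manuscript*

**Summary.** Planar Brownian motion has a dense set of points of infinite multiplicity, and near such points its trace is arbitrarily well connected. We show that these points do not short-circuit the trace. The range of planar simple random walk, equipped with its graph distance or with its effective resistance, is tight after a deterministic rescaling, and every subsequential limit is a metric on the Brownian trace which induces the Euclidean topology. As a consequence, the random walk on the range converges along subsequences to a diffusion on the Brownian trace. This diffusion is reversible for the occupation measure and has jointly continuous local times at all points. Uniqueness of the limits is not proved.

## 1. Introduction

### 1.1. Problem and results

Let $B$ be a planar Brownian motion started at $0$. We write $X=B[0,1]$ for its trace and $\mu$ for its occupation measure up to time $1$. Dvoretzky, Erdős and Kakutani [DEK] discovered that $B$ visits some points infinitely often. Let $N_x(r)$ be the number of passages from $x$ to distance $r$. The following result, which extends work of Bass, Burdzy and Khoshnevisan [BBK], shows how common such points are; see also [DPRZ] and [J].

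**Theorem A (Aïdékon, Hu and Shi [AHS]).** *For a Brownian excursion in a disc and each $\alpha\in(0,2)$, there is a nonzero measure $\mathcal M^\alpha_\infty$ of dimension $2-\alpha$, carried by points $x$ at which $N_x(r)\sim\alpha\log(1/r)$.*

This paper is about the intrinsic geometry that all these self-intersections create. Let $S$ be simple random walk on $\mathbb Z^2$. Let $\mathcal R_{i,j}$ be the graph of the vertices and edges that it uses between times $i$ and $j$, each edge being counted once. We denote by $\mathsf d_{i,j}$ **either the graph distance or the effective resistance** on $\mathcal R_{i,j}$.

The study of these metrics, and of the random walk on $\mathcal R_{0,n}$, goes back to [BHK] and [HWBM]. Their scaling limits are known when Brownian motion has no multiple points.

**Theorem B (Croydon [C1]; Croydon and Shiraishi [CS]).** *In $\mathbb Z^d$, $d\ge4$, the rescaled range converges to an interval for both metrics. The rescaled random walk on the range converges to $(B_{|\beta_t|})_{t\ge 0}$, where $\beta$ is an independent linear Brownian motion and the range is that of the infinite walk.*

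In the plane a new difficulty appears. Theorem A describes many points around which the number of strands tends to infinity. Distances in such regions are much smaller than typical, and the regions might join up into curves of zero length. We prove that they do not. Put

$$a_n=\mathbb E\Big[\max_{0\le i\le j\le n}\mathsf d_{i,j}(S_i,S_j)\Big],\qquad B^n_t=\sqrt{2/n}\,S_{nt},\qquad D^n(s,t)=\frac{\mathsf d_{0,n}(S_{ns},S_{nt})}{a_n},$$

with linear interpolation between integer times.

**Theorem 1.1.** *The following holds for the graph distance and for the effective resistance.*

*(i) For each $\theta<3/8$ there is $c>0$ such that $c(n/m)^\theta\le a_n/a_m\le 2n/m$ for all $1\le m\le n$.*

*(ii) The sequence $(B^n,D^n)$ is tight in $C([0,1],\mathbb R^2)\times C([0,1]^2)$.*

*(iii) If $(B,D)$ is a subsequential limit, then almost surely*
$$D(s,t)=0\iff B_s=B_t\qquad\text{for all }s,t\in[0,1].\tag{1.1}$$
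*Thus $D$ is a metric on $X$, and it induces the Euclidean topology. Along the subsequence, $(\mathcal R_{0,n},\mathsf d_{0,n}/a_n)$ with its uniform probability measure converges in law to $(X,D,\mu)$ in the Gromov–Hausdorff–Prokhorov sense. The metric $D$ is geodesic in the first case and is a resistance metric in the second.*

In particular, without passing to a subsequence, all pairs of vertices at Euclidean distance at least $\delta\sqrt n$ are simultaneously at intrinsic distance of order $a_n$, in probability.

Let $Y^n$ be simple random walk on $\mathcal R_{0,n}$ started at $0$. Let $b_n=4\pi n a_n/\log n$, where $a_n$ is taken for the effective resistance.

**Theorem 1.2.** *Consider a subsequence along which $(B^n,D^n)$ converges in law to $(B,D)$, for the effective resistance. Jointly with this convergence, the conditional law given $S$ of $(\sqrt{2/n}\,Y^n_{b_nt})_{t\ge0}$ converges to the law of a continuous strong Markov process $Y$ on $X$. The process $Y$ is $\mu$-symmetric, it has jointly continuous local times, and its mean commute time between any $x,y\in X$ is $D(x,y)$.*

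Both theorems concern subsequential limits. We do not prove that the limit is the same along all subsequences.

### 1.2. A brief description of the proofs

Parts (i) and (ii) are proved together. Suppose that the growth estimate in (i) holds below scale $n$. Then $D^n$ has a modulus of continuity. Splitting the path at the extrema of its first coordinate, we find a piece that runs from left to right and whose two ends are at intrinsic distance of order $a_n$. We call such a piece a *barrier*. A walk which is $K$ times longer contains on average at least $K^{3/8-o(1)}$ barriers in series, and this carries the growth estimate to a larger scale.

For (iii), barriers have to be placed on every route between two given points. We show that barriers accumulate at every local cut time, and combine this with the following tool.

**Proposition 1.3.** *Almost surely, for all distinct $x,y\in X$, there are compact sets $P,Q$ such that $X=P\cup Q$, the set $P\cap Q$ is finite, $x\notin Q$ and $y\notin P$.*

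To prove it we add a critical loop soup to the path, which turns the trace into a first passage set $A$ of the Gaussian free field. We show that every continuum in $A$ meets one of countably many sets of very small dimension. Given $A$, one cannot tell which loops belong to the path. This remaining randomness gives, around each point of these small sets, many independent chances of cutting the path at finitely many points.

### 1.3. Comparison with previous works

Burdzy [B1] proved that planar Brownian motion has cut points. Counting cut times gives a polynomial lower bound on the expected end-to-end resistance, and loop erasure gives an upper bound; see [BL1], [L] and [LSW1]. These bounds have different exponents, so they do not yield tightness. Nor do they bound from below the distance between two points inside the trace. In three dimensions, the graph distance is studied by Shiraishi [S]. Results of the same nature as Theorem 1.1 for gaskets of conformal loop ensembles are due to Ambrosio, Miller and Yuan [AMY].

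Several ideas below are borrowed. The splitting at extrema is that of Hammersley and Welsh [HW]. The Markov property at cut times is due to Virág [V]. Exchanging loops between a path and a soup is in the spirit of Werner's rewiring property [W]; we do it through the decomposition of Sapozhnikov and Shiraishi [SS]. Section 3 rests on the theory of first passage sets of Aru, Lupu and Sepúlveda [ALS1, ALS2]. Lowering the level by small steps, as we do there, is also used in [AS] to study distances between CLE$_4$ loops; see [KKMT] for the resulting metric. Separation properties like Proposition 1.3 are asked about in the problem lists of [B2] and [MP].

The paper is arranged as follows.

- Section 2 contains the known results that we use and two preparatory lemmas.
- Section 3 studies the continua contained in a first passage set.
- Section 4 proves Proposition 1.3.
- Section 5 proves parts (i) and (ii) of Theorem 1.1. It is independent of Sections 3 and 4.
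- Section 6 proves part (iii) and Theorem 1.2.
- Section 7 lists what remains open.

We identify $\mathbb R^2$ with $\mathbb C$. We write $\mathcal B(x,r)$ and $\mathcal C(x,r)$ for open discs and circles, and $\mathbb D=\mathcal B(0,1)$. A *continuum* is a compact connected set with more than one point. Upper box dimension is denoted by $\overline{\dim}$. Integer parts are omitted. Events that assert the existence of certain compact sets are analytic, and all probability spaces are taken complete.

## 2. Preliminaries on Brownian paths and loop soups

### 2.1. Crossings and cut times

A *crossing* of an annulus is a piece of path that joins the two boundary circles and otherwise lies between them. A *uniform crossing* is the first crossing made by a Brownian motion started uniformly on one of the circles. The law of its trace does not depend on which circle is used.

**Fact 2.1** ([LSW1], [L]). *(i) Take $j+k$ independent uniform crossings of an annulus whose radii have ratio $R$. The union of the first $j$ misses the union of the other $k$ with probability $R^{-\xi(j,k)+o(1)}$. Here $\xi(1,1)=5/4$, while $\xi(1,3)>2$ and $\xi(2,2)>2$.*

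*(ii) The expected number of $i<n$ with $S[0,i]\cap S[i+1,n]=\emptyset$ is $n^{3/8+o(1)}$.*

We call $t\in(u,v)$ a *cut time* of $w[u,v]$ if $w[u,t]\cap w(t,v]$ and $w[u,t)\cap w[t,v]$ are both empty. Let $W$ be the Brownian excursion from $0$ to $\infty$ in the upper half-plane $\mathbb H$.

**Fact 2.2** ([V]). *The cut times of $W$ form an unbounded closed subset of $(0,\infty)$ which accumulates at $0$. Let $\tau$ be the first cut time after a fixed positive time. Let $g$ be the conformal map from the unbounded component of $\mathbb H\setminus W[0,\tau]$ onto $\mathbb H$ with $g(W_\tau)=0$ and $g(z)\sim z$ at infinity. Given $W[0,\tau]$, the path $g(W_{\tau+\cdot})$ is a time-changed copy of $W$.*

The next lemma is a version of the theorem of Burdzy and Lawler [BL2] that cut points are not double points.

**Lemma 2.3.** *Almost surely the following holds. Let $X=P\cup Q$, with $P,Q$ compact and $P\cap Q$ finite. If $p\in P\cap Q$ is isolated neither in $P$ nor in $Q$, then $p$ is visited only once during $[0,1]$.*

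*Proof.* The points $B_0$ and $B_1$ are a.s. visited once. Suppose that $p$ is visited at least twice. Each excursion away from $P\cap Q$ lies in $P\setminus Q$ or in $Q\setminus P$. Only finitely many excursions exceed a given diameter, so there is an excursion of each kind with an end at $p$.

Hence there are a rational $R>0$ and an integer $M$ with the following property. For all small $r$ and all $x\in\mathcal B(p,r)$, among the first $M$ crossings of $\{r<|z-x|<R\}$ there are four that split into two nonempty groups with disjoint unions.

Fix $x$ and the ranks of these four crossings. Given the past up to its starting point, each crossing is a Brownian excursion across the annulus. By Harnack's inequality, the first crossing of $\{2r<|z-x|<R/2\}$ that it contains has bounded density with respect to a uniform crossing. By Fact 2.1, the event has probability $O(r^{2+c})$ with $c>0$. A union bound over the $O(r^{-2})$ points of a grid in a bounded region ends the proof. $\square$

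### 2.2. Loop soups and first passage sets

The Brownian loop measure is
$$\int dz\int_0^\infty\frac{dt}{2\pi t^2}\,\mathbb P^t_{z,z},$$
where $\mathbb P^t_{z,z}$ is the law of the bridge from $z$ to $z$ of duration $t$. A *soup of intensity $c$* in a domain is a Poisson process whose intensity is $c$ times this measure, restricted to the loops in the domain. It is conformally invariant [LW].

**Fact 2.4** ([SS, Theorem 1.1], with [LSW2]). *Let $\gamma$ be a radial SLE$_2$ from $1$ to $0$ in $\mathbb D$; it is a simple curve. Let $\Gamma$ be the union of $\gamma$ and of the loops meeting $\gamma$ in an independent soup of intensity $1$ in $\mathbb D$. Then $\Gamma$ has the law of the trace of Brownian motion from $0$, stopped on $\partial\mathbb D$ and conditioned to exit at $1$.*

The cited theorem has a uniform exit point, and the version above follows by rotation invariance.

Take a zero-boundary Gaussian free field in a simply connected domain $O$, with height gap $2\lambda$. Its first passage set of level $-a$ will be called an *FPS of depth $a$*, and is regarded as a relatively closed subset of $O$. For $u,v>0$ with $u+v\ge2\lambda$, each component of the complement of the two-valued set $\mathbb A_{-u,v}$ is a Jordan domain carrying the label $-u$ or $v$.

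**Fact 2.5** ([ASW], [ALS1], [ALS2]). *These sets are conformally invariant in law. Moreover:*

*(i) The FPS increases with its depth, is empty at depth $0$, and a.s. misses any given point. In $\mathbb D$, only finitely many of its complementary components exceed a given diameter.*

*(ii) If $u\le a$, an FPS of depth $a$ is obtained from $\mathbb A_{-u,v}$ by adding, in each component with label $l$, an independent FPS of depth $a+l$.*

*(iii) Take a soup of intensity $1/2$ and an independent Poisson process of boundary-to-boundary excursions, with intensity a suitable constant times $a^2$ times the excursion measure. Form the union of the excursions and of all loops joined to them by finite chains of loops. Its closure is an FPS of depth $a$.*

**Fact 2.6** ([ASW], [SW], [APP]). *The set $\mathbb A_{-2\lambda,2\lambda}$ is a CLE$_4$ carpet, and its labels are independent and symmetric. The loops are disjoint Jordan curves, and in $\mathbb D$ only finitely many exceed a given diameter.*

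*If one removes from a simply connected subdomain the filled loops that are not contained in it, the loops in the remaining components form conditionally independent CLE$_4$'s.*

*In nested CLE$_4$, a.s. no continuum lies in the interiors of infinitely many loops.*

### 2.3. Cutting compact sets

We say that a compact set $X$ is *cut between* $E$ and $E'$ if $X=P\cup Q$ for compact sets $P,Q$ such that $P\cap Q$ is finite, $Q\cap E=\emptyset$ and $P\cap E'=\emptyset$. It is *cut across* a closed annulus $U$ if it is cut between the closed inner disc $E$ and the closed exterior $E'$ of $U$. Note that

$$\text{if $X$ is cut across $U$, so is every compact $X'$ with }X'\cap U\subset X.\tag{2.1}$$

Indeed, one can use the sets $X'\cap(P\cup E)$ and $X'\cap(Q\cup E')$.

Let $Z_r$ be the set of $x$ such that $X$ is not cut between $\{x\}$ and $\mathcal B(x,r)^c$. It is a closed subset of $X$, and it grows as $r$ decreases.

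**Lemma 2.7.** *If none of the sets $Z_r\cap\mathbb D$ contains a continuum, then they are all empty.*

*Proof.* Let $x\in\mathbb D$ and $r<1-|x|$. The compact set $Z_{r/2}\cap\overline{\mathcal B}(x,r)$ is totally disconnected. So there is an open set $\Omega$ with $x\in\Omega\subset\mathcal B(x,r/2)$ whose boundary misses $Z_{r/2}$.

For $y\in\partial\Omega$, let $(P_y,Q_y)$ cut $X$ between $\{y\}$ and $\mathcal B(y,r/2)^c$. Finitely many of the open sets $Q_y^c$ cover $\partial\Omega$. Using only these $y$, put
$$P=(X\cap\overline\Omega)\cup\bigcup_yP_y,\qquad Q=(X\setminus\Omega)\cap\bigcap_yQ_y.$$
Then $X=P\cup Q$ and $P\cap Q\subset\bigcup_y(P_y\cap Q_y)$. Also $x\notin Q$ and $P\subset\mathcal B(x,r)$. Hence $x\notin Z_r$. $\square$

## 3. Continua in a first passage set

Let $G$ be an open set and $\eta\in(0,1)$. A point $y$ is *$\eta$-porous for $G$* if the set of integers $k\ge 1$ such that
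$$\mathcal B(w,\eta2^{-k})\subset G\quad\text{for some $w$ with }2^{-k}\le|w-y|\le2^{1-k}$$
has upper density greater than $\eta$.

**Proposition 3.1.** *Let $\kappa:(0,1)\to(0,\infty)$ be any function, and let $A$ be an FPS of depth $2\lambda$ in $\mathbb D$. Almost surely there are countably many sets $K_i$ and numbers $\eta_i$ such that:*

*(a) $\overline{\dim}\,K_i<\kappa(\eta_i)$;*

*(b) every point of $K_i$ is $\eta_i$-porous for $\mathbb D\setminus A$;*

*(c) every continuum contained in $A$ meets some $K_i$.*

### 3.1. Preliminary estimates

Let $0<\varepsilon<\lambda$. We call a component of $\mathbb D\setminus\mathbb A_{-\varepsilon,2\lambda-\varepsilon}$ *low* if its label is $-\varepsilon$, and *high* otherwise.

**Lemma 3.2.** *Almost surely:*

*(i) every connected subset of $\mathbb D$ that misses the low components lies in the closure of a single high component;*

*(ii) for each high component $H$, the set $\overline H\cap\partial\mathbb D$ is a countable union of sets of upper box dimension at most $\varepsilon/\lambda$.*

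*Proof.* We recall the construction in [AS, Section 3.2.1]. One draws the level line from $-i$ to $i$ with values $-\varepsilon$ and $2\lambda-\varepsilon$ on its two sides. In each complementary domain, one draws the level line joining the two ends of its circular boundary arc. The new curve touches the arc, but it meets the earlier curve only at its ends. The domain between the two curves is a low or a high component.

One repeats this in the remaining domains, each of which is bounded by a circular arc and a crosscut. Every crosscut that is drawn has a low component on one side and a high one on the other. Together with these two components, it forms an open set.

(i) Low components are complementary components of the FPS of depth $\varepsilon$. By Fact 2.5(i), along an infinite nested sequence of remaining domains the diameters of the crosscuts tend to $0$. Such a sequence therefore shrinks to a boundary point.

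So each point of $\mathbb D$ lies in a component or on a crosscut. The complement in $\mathbb D$ of the low components is thus the disjoint union of the sets $\overline H\cap\mathbb D$, with $H$ high, and each of these is relatively open in it.

(ii) Let $H$ be a high component created in a remaining domain. After mapping that domain to $\mathbb H$, the new curve is an SLE$_4(-\varepsilon/\lambda)$ with its force point on the side of the circular arc. By [MW, Theorem 1.8], it comes within distance $\delta$ of a given point on that side with probability $\delta^{q+o(1)}$, where
$$q=(2-\varepsilon/\lambda)^2/4\ge1-\varepsilon/\lambda.$$
By scaling, Markov's inequality and the Borel–Cantelli lemma, it meets each compact interval on that side in a set of upper box dimension at most $\varepsilon/\lambda$. The conformal map extends analytically across the open arc, so (ii) holds for $H$.

By conformal invariance, the probability that the component containing $z$ is high and violates (ii) does not depend on $z$. The first two generations of curves a.s. stay away from the point $1$. So the probability that the component of $z$ is created in a remaining domain tends to $1$ as $z\to1$. The probability of a violation is therefore $0$. $\square$

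Write $z_k(\zeta)=(1-2^{-k})\zeta$ for $\zeta\in\partial\mathbb D$ and $k\ge1$.

**Lemma 3.3.** *For $b,\beta>0$ there is $\rho>0$ with the following property. Let $F$ be an FPS of depth at most $b$ in $\mathbb D$. Almost surely, for all large $n$ and all $\zeta\in\partial\mathbb D$, all but at most $\beta n$ of the discs $\mathcal B(z_k(\zeta),2^{-k-1})$, $k\le n$, contain a disc of radius $\rho2^{-k}$ that misses $F$.*

*Proof.* We may take the depth equal to $b$. Let $z_k=z_k(1)$ and $\Delta_k(s)=\mathcal B(z_k,s2^{-k})$. By a union bound over $2^{n+5}$ equally spaced directions, it is enough to find $\rho<1/8$ such that
$$\mathbb P\big(\#\{k\le n:F\cap\Delta_k(\rho)\ne\emptyset\}>\beta n\big)\le2\cdot3^{-n}.\tag{3.1}$$

Use the representation of Fact 2.5(iii), and let $\nu$ be the total intensity of loops and excursions. The discs $\Delta_k(1/4)$ are disjoint. For $s<1/8$, let $J(w)$ be the number of $k\le n$ such that the path $w$ meets $\overline{\Delta_k(s)}$ and is not contained in $\Delta_k(1/4)$. We claim that
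$$\nu(J\ge m)\le n\,\delta(s)^m\quad\text{for all }m\ge1,\qquad\text{where }\delta(s)\to0\text{ as }s\to0.\tag{3.2}$$

Points are polar and $\nu$ is Möbius invariant. Hence $\nu(J\ge1)\le n\,o(1)$ as $s\to0$, which deals with $m\le2$.

The Green function $G(z,z_k)=\log|(1-zz_k)/(z-z_k)|$ is at least $\log(1/s)$ on $\Delta_k(s)$. It is at most $C2^{-|j-k|}$ on $\Delta_j(1/4)$ for $j\ne k$, and at most $2/u$ everywhere, where $u=2^k|z-z_k|$. So Brownian motion started in one of the small discs $\overline{\Delta_j(s)}$ reaches another one before $\partial\mathbb D$ with probability at most $p=C/\log(1/s)$. The strong Markov property now gives (3.2) for the excursions.

If a rooted loop has $J\ge m\ge3$, then one of its two halves visits $l=\lceil m/2\rceil\ge2$ small discs. Half of a bridge has density at most $2$ with respect to Brownian motion. Let $\tau$ be the time at which Brownian motion killed on $\partial\mathbb D$ has visited $l$ small discs. Integrating over the duration, we see that these loops have mass at most
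$$C\int_{\mathbb D}\mathbb E_z[\tau^{-1};\tau<\infty]\,dz.$$
If the first small disc visited has index $k$, then $\tau$ exceeds the exit time from $\mathcal B(z,c(1+u)2^{-k})$. By the Cauchy–Schwarz inequality, the contribution of this $k$ is at most
$$C\int4^k(1+u)^{-2}\big(u^{-1}p^{\,l-1}\big)^{1/2}dz\le Cp^{m/8}.$$
This proves (3.2).

Choose $s$ so small that $\int(e^{6J/\beta}-1)\,d\nu\le n$ for all $n$. By the exponential formula for Poisson processes, $\mathbb P(\sum_wJ(w)>\beta n/2)\le e^{-2n}$.

Suppose that $k$ is counted in no $J(w)$ and that $F$ meets $\Delta_k(\rho)$, where $\rho<s$. Then a finite chain of loops contained in $\Delta_k(1/4)$ joins $\Delta_k(\rho)$ to $\partial\Delta_k(s)$. These events are independent for different $k$, and by scaling they have a common probability $\pi(\rho)$.

We have $\pi(\rho)\to0$ as $\rho\to0$. Otherwise, with positive probability the event for $k=1$ would hold for all $\rho$ while some excursion separated $z_1$ from $\partial\Delta_1(s)$. This would put $z_1$ in $F$, contrary to Fact 2.5(i). Taking $\rho$ with $2\pi(\rho)^{\beta/2}\le1/3$ gives (3.1). $\square$

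Call a simply connected domain $O\subset\mathbb D$ *admissible* if a conformal map $f:\mathbb D\to O$ extends continuously to $\overline{\mathbb D}$. Put $f_\phi(z)=f(e^{i\phi}z)$.

**Lemma 3.4.** *For $b>0$ there is $\eta(b)\in(0,1)$ with the following property. Let $O$ be admissible. Let $F$ be an FPS of depth at most $b$ in $\mathbb D$, and let $K\subset\partial\mathbb D$ be a set, possibly depending on $F$, with $\overline{\dim}\,K<1/4$. Almost surely, for Lebesgue-almost every $\phi$, we have $\overline{\dim}\,f_\phi(K)\le3\,\overline{\dim}\,K$, and all points of $f_\phi(K)$ are $\eta(b)$-porous for $O\setminus f_\phi(F)$.*

*Proof.* Let $\delta_k(\zeta)=2^{-k}|f_\phi'(z_k(\zeta))|$. Since $O$ has finite area, $\int\delta_k(\zeta)^2d\phi\le C2^{-k}$. So the set of $\phi$ for which $\delta_k(\zeta)>2^{-k/3}$ has measure at most $C2^{-k/3}$.

Apply this to a $2^{-k}$-net of $K$, which has $O(2^{k/4})$ points. The Borel–Cantelli lemma and Koebe's distortion theorem show that, for almost every $\phi$,
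$$\delta_k(\zeta)\le C_\phi2^{-k/3}\qquad\text{for all }k\ge1,\ \zeta\in K.$$
With $R_k=\sum_{j\ge k}\delta_j(\zeta)$, it follows that
$$|f_\phi(\zeta)-f_\phi(z_k(\zeta))|\le CR_k\le C'_\phi2^{-k/3}.$$
Hence $f_\phi$ is $\frac13$-Hölder on $K$, which gives the bound on the dimension.

Fix $\zeta\in K$ and let $y=f_\phi(\zeta)$. By Koebe's theorem, $R_k/R_{k+1}=1+\delta_k/R_{k+1}$ is bounded by an absolute constant. Call $k$ *wide* if $\delta_k\ge R_{k+1}/10$. For large $n$ we have $\sum_{k\le n}\log(R_k/R_{k+1})\ge0.23\,n$, and each index that is not wide contributes at most $0.1$. So at least $2\beta n$ of the indices $k\le n$ are wide, where $\beta>0$ is an absolute constant.

Take $\rho$ from Lemma 3.3 for this $\beta$. At least $\beta n$ wide indices $k\le n$ then come with a disc that misses $F$. For such $k$, Koebe's theorem gives a disc $\mathcal B(w_k,c\rho\delta_k)\subset O\setminus f_\phi(F)$ with
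$$c\,\delta_k\le|w_k-y|\le CR_k\le11C\delta_k.$$

Let $j(k)$ be the dyadic scale of $|w_k-y|$. At each wide index $R_k$ drops by a factor of at least $1.1$, so the map $k\mapsto j(k)$ has bounded multiplicity. Since the ratios $R_k/R_{k+1}$ are bounded, $j(k)\le Cn$ for large $n$. The constants in these last steps are absolute, so $y$ is $\eta$-porous with $\eta$ depending only on $b$. $\square$

### 3.2. Proof of Proposition 3.1

We say that a continuum *exits* $O$ if it meets both $O$ and $\partial O$.

**Lemma 3.5.** *Let $O$ be admissible, let $b$ be a positive multiple of $2\lambda$, and let $\eta=\eta(b)$. Let $F$ be an FPS in $O$ whose depth is a multiple of $2\lambda$ in $[0,b]$. Almost surely there is a countable family of sets, each of upper box dimension less than $\kappa(\eta)$ and made of $\eta$-porous points for $O\setminus F$, whose union:*

- *contains a dense subset of $\partial O$;*
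- *meets every continuum $C$ that exits $O$ and satisfies $C\cap O\subset F$.*

*Proof.* Choose $\varepsilon$ such that $2\lambda/\varepsilon$ is an integer and $3\varepsilon/\lambda<\min(\kappa(\eta),3/4)$. We prove the statement for all admissible domains and all depths $m\varepsilon\le b$, by induction on $m$. It matters here that $\eta$ does not depend on $\varepsilon$.

Write $F=f_\phi(F_0)$, where $F_0$ is an FPS in $\mathbb D$ and $\phi$ is uniform and independent of $F_0$. Put in the family the singletons $\{f_\phi(\zeta)\}$, for $\zeta$ in a countable dense subset of $\partial\mathbb D$. They are porous by Lemma 3.4. For $m=0$ nothing more is needed, because $F$ is empty.

Let $m\ge1$, and build $F_0$ from $\mathbb A_{-\varepsilon,2\lambda-\varepsilon}$ as in Fact 2.5(ii). Add to the family the images under $f_\phi$ of the sets in Lemma 3.2(ii). By Lemma 3.4 they have the required dimension and porosity. The image $O'$ of a low component is admissible, and $F\cap O'$ is conditionally an FPS of depth $(m-1)\varepsilon$. Add also the families that the induction hypothesis gives for all these $O'$.

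Let $C$ exit $O$, with $C\cap O\subset F$. If $C$ meets some $O'$, then it exits $O'$, and we are done. Otherwise let $C_0$ be a component of $C\cap O$. Since $C$ is a continuum, the closure of $C_0$ meets $\partial O$. By Lemma 3.2(i), the connected set $f_\phi^{-1}(C_0)$ lies in the closure of a high component $H$. It accumulates at some $\zeta\in\overline H\cap\partial\mathbb D$, and then $f_\phi(\zeta)\in C$. $\square$

*Proof of Proposition 3.1.* By Fact 2.5(ii), we can build $A$ by sampling nested CLE$_4$, changing the depth by $\pm2\lambda$ inside each loop and stopping in a loop when the depth becomes $0$. Consider the following countable family of domains:

1. the disc $\mathbb D$ and the interiors of all these loops;
2. for each domain $O$ of type 1 with positive depth, and each line $L$ with rational equation, the components left in $O$ after removing $L$ and the closed filled next-generation loops that meet $L$.

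Domains of type 1 are Jordan domains. When $L$ meets $O$, a domain of type 2 is a complementary component of a locally connected continuum, made of $\partial O$, a segment, and Jordan curves whose diameters tend to $0$. So all these domains are admissible, by the theorems of Torhorst and Carathéodory. By Facts 2.5 and 2.6, the part of $A$ in each of them is conditionally an FPS. Let $(K_i)$ be the union of the families given by Lemma 3.5. Then (a) and (b) hold.

Let $C\subset A$ be a continuum. By Fact 2.6 there is a smallest domain $O$ of type 1 that contains $C$, and its depth is positive. Consider the next-generation loops in $O$. There are three cases.

- If $C$ meets the interior of a loop, then it exits that interior.
- If $C$ is covered by the loops, then it lies in a single loop, since by Sierpiński's theorem a continuum has no nontrivial countable partition into closed sets. So $C$ contains an arc of that loop, and it meets the dense set of Lemma 3.5.
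- Otherwise some $x\in C$ lies in no closed filled loop. Take a rational line that separates $x$ from another point of $C$. Then $C$ exits the corresponding domain of type 2 that contains $x$.

In each case $C$ meets some $K_i$. $\square$

## 4. Separating the trace by finite sets

### 4.1. Removing the large loops

In the setting of Fact 2.4, let $\Gamma^\rho$ be the union of $\gamma$ and of the attached loops of diameter less than $\rho$.

**Lemma 4.1.** *Almost surely, for each $d>0$ and all small $\rho$, the set $\Gamma^\rho$ is a finite union of compact sets, called cells, which have diameters less than $d$ and finite pairwise intersections.*

*Proof.* Parametrize $\gamma$ by capacity on $[0,\infty]$. For rational $t$, let $\Gamma_t$ be the union of $\gamma[t,\infty]$ and of the attached loops that miss $\gamma[0,t]$. By the Markov property of SLE and the conformal invariance of the soup, $\Gamma_t$ is a conformal image of a copy of $\Gamma$.

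Near its exit point, the reversed Brownian path is absolutely continuous with respect to a conformal image of $W$. By Fact 2.2, it has cut times arbitrarily close to that point. So for a dense set of $s$ there are $t<s$ and compact sets $P,Q$ with
$$\Gamma_t=P\cup Q,\qquad P\cap Q=\{\gamma(s)\},\qquad\gamma[t,s]\subset P,\qquad\gamma[s,\infty]\subset Q.$$

Fix such an $s$. Let $h$ be so small that the closure of $\Delta=\mathcal B(\gamma(s),h)$ misses $\gamma[0,t]$. The compact set $\gamma[0,s]\setminus\Delta$ misses $Q$, and $\gamma[s,\infty]\setminus\Delta$ misses $P$. Choose disjoint closed neighbourhoods $N_P$ and $N_Q$ of these two sets, within distance $h$ of them, which still miss $Q$ and $P$ respectively.

For small $\rho$ we have $\Gamma^\rho\setminus\Delta\subset N_P\cup N_Q$ and $\Gamma^\rho\cap\overline\Delta\subset\Gamma_t$. Then the sets
$$P'=\Gamma^\rho\cap\big(N_P\cup(P\cap\overline\Delta)\big),\qquad Q'=\Gamma^\rho\cap\big(N_Q\cup(Q\cap\overline\Delta)\big)$$
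cover $\Gamma^\rho$ and meet only at $\gamma(s)$. They lie within distance $h$ of $\gamma[0,s]$ and of $\gamma[s,\infty]$ respectively.

Do this for times $s_1<\dots<s_m$ that divide $\gamma$ into arcs of diameter less than $d/2$. The cells are $Q'_1\cap\dots\cap Q'_j\cap P'_{j+1}$ for $0\le j\le m$, where $P'_{m+1}=\Gamma^\rho$. Since $\gamma$ is simple, their diameters are less than $d$ when $h$ is small. $\square$

Define the annuli
$$U_k(x)=\{2^{-k-1}\le|z-x|\le2^{2-k}\},\qquad V_k(x)=\{2^{-k-2}<|z-x|<2^{3-k}\}.$$

**Lemma 4.2.** *For $M\ge1$ and $\beta>0$ there is $\rho>0$ with the following property. Let $N\le M$, and let $g_i(z)=x_i+e^{i\phi_i}z/4$ with $x_i\in U_0(0)$, for $i\le N$. Let $(\gamma_i,\Gamma_i^\rho)$ be independent copies of $(\gamma,\Gamma^\rho)$. Then $\bigcup_ig_i(\Gamma_i^\rho)$ is cut across $U_0(0)$ with probability at least $1-\beta$.*

*Proof.* Let $d(g)$ be the supremum of the numbers $d\le1/2$ for which there is an open set $\Omega$, with $\mathcal B(0,1)\subset\Omega\subset\mathcal B(0,2)$, such that no point of $\partial\Omega$ is within distance $d$ of two of the curves $g_i(\gamma_i)$.

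Each curve a.s. misses any given point other than its ends. So it misses a dense subset of each other curve, and the pairwise intersections contain no arc. Their union is therefore compact and totally disconnected, and we can choose $\partial\Omega$ disjoint from it. Thus $d(g)>0$ a.s.

Moreover $|d(g)-d(g')|\le\max_i\sup_{\mathbb D}|g_i-g'_i|$, and $g$ ranges over a compact set. Hence there is $d>0$ such that $\mathbb P(d(g)>2d)\ge1-\beta/2$ for every $g$. By Lemma 4.1, choose $\rho\le d$ such that, with probability at least $1-\beta/2$, all the sets $g_i(\Gamma_i^\rho)$ have decompositions into cells of diameter less than $d$.

On these two events, let $P$ be the union of the cells that meet $\overline\Omega$, and let $Q$ be the union of the other cells. A point common to a cell of $P$ and a cell of $Q$ is within distance $d$ of $\partial\Omega$. By the choice of $\Omega$, the two cells have the same index $i$. So $P\cap Q$ is finite. $\square$

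### 4.2. Resampling the path inside a first passage set

Take the soup $\mathcal L$ and the excursions of Fact 2.5(iii), in $\mathbb D$ and for depth $2\lambda$. Add one independent excursion conditioned to hit $\mathcal C(0,1/2)$, and let $A$ be the resulting closed set. The excursions that hit this circle have finite intensity, so the law of $A$ is absolutely continuous with respect to that of the FPS.

After it hits the circle, the added excursion is a Brownian motion stopped on $\partial\mathbb D$. In this subsection $X$ denotes the trace of that Brownian motion, and $Z_r$ refers to this set.

**Proposition 4.3.** *For each $\eta\in(0,1)$ there is $\kappa(\eta)>0$ such that almost every realization of $A$ has the following property. For every set $K$ with $\overline{\dim}\,K<\kappa(\eta)$, almost surely given $A$, no point of $K\cap\mathbb D$ which is $\eta$-porous for $\mathbb D\setminus A$ belongs to $\bigcup_rZ_r$.*

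*Proof of Proposition 1.3, assuming Proposition 4.3.* Apply Proposition 3.1 with this function $\kappa$, and condition on $A$. Almost surely no $K_i$ meets any $Z_r\cap\mathbb D$. Since $Z_r\cap\mathbb D\subset A$, these sets contain no continuum. By Lemma 2.7 they are empty.

The property of being cut passes to compact subsets. So it holds around every point for the trace of a Brownian motion stopped at distance $1/4$ from its starting point. By scaling, the same is true for any distance, and hence for $B[0,1]$. $\square$

*Proof of Proposition 4.3.* Fix $k_0\ge5$, $n\ge k_0$, and $x$ with $|x|\le1-2^{4-k_0}$. Write $U_k=U_k(x)$ and $V_k=V_k(x)$. Call $k$ *hollow* if $U_k$ contains a point at distance at least $\eta2^{-k}$ from $X$.

Let $E(x,n)$ be the event that at least $\eta n$ scales in $[k_0,n]$ are hollow, and that $X$ is cut across no $U_k$ with $k\in[k_0,n]$. We shall find $\kappa=\kappa(\eta)>0$ and events $E'(x,n)$ such that
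$$\mathbb P(E'(x,n))\le10\cdot8^{-n},\qquad\mathbb P\big(E(x,n)\setminus E'(x,n)\,\big|\,A\big)\le5\cdot2^{-2\kappa n}.\tag{4.1}$$

Let $\mathcal I$ be one of the five residue classes modulo $5$ in $[k_0,n]$. The annuli $V_k$, $k\in\mathcal I$, are disjoint and contained in $\mathbb D$.

We split off from the path a finite sequence of *steps*. Whenever the path is in some $U_k$ with $k\in\mathcal I$ and no step is in progress, a step of scale $k$ begins. It lasts until the path is at distance $2^{-k-2}$ from the point where the step began. Let $N_k$ be the number of steps of scale $k$.

*Hollow scales have few steps.* We claim that, for some $M_0=M_0(\eta)$,
$$\mathbb P\Big(\sum_{k\in\mathcal I\text{ hollow}}N_k>M_0n\Big)\le8^{-n}.\tag{4.2}$$
If $k$ is hollow, then $X$ misses one of $C(\eta)$ fixed discs of radius $\eta2^{-k-1}$ centred in $U_k$. There are at most $(1+C(\eta))^n$ ways to choose a set of scales and one such disc for each of them. Fix a choice.

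When a step of a chosen scale $k$ begins, join its starting point to the centre of the chosen disc by a curve in $U_k$ of length at most $20\cdot2^{-k}$. With conditional probability at least $p(\eta)>0$, the path follows this curve within distance $\eta2^{-k}/16$. It then hits the disc, without leaving $V_k$, after completing at most $160$ steps.

By the strong Markov property, the probability of making more than $161\,l$ steps of the chosen scales while missing all the chosen discs is at most $(1-p(\eta))^l$. Taking $l$ to be a large multiple of $n$ proves (4.2).

*Pooling the large loops.* Call *skeleton* the data of the path outside the steps, including the endpoints of all the steps. Given the skeleton, the steps are independent Brownian motions from the centre of a disc to a given boundary point. By Fact 2.4, we may construct their traces as independent SLE$_2$ curves with attached loops.

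Let $M=10M_0/\eta$, choose $\beta$ with $2(2\beta)^{\eta/20}\le1/8$, and take $\rho$ from Lemma 4.2. At scale $k$, call a loop *large* if its diameter is at least $\rho2^{-k-2}$. The *pool* of scale $k$ consists of the large loops attached to steps of scale $k$, together with the large loops of $\mathcal L$ contained in $V_k$.

Let $\mathcal H$ be the $\sigma$-field that records the whole construction, except that it forgets where each loop in a pool came from. Two observations are essential.

First, $A$ is $\mathcal H$-measurable. Indeed, every attached loop meets an SLE$_2$ curve. So $A$ is obtained from the skeleton, the curves and the other excursion pieces by adding all finite chains of loops, whatever their origin, and taking the closure.

Second, given the skeleton and the curves, a pool is a superposition of independent Poisson processes. So, given $\mathcal H$, the origins of all the pooled loops are independent. A loop in the pool of scale $k$ comes from $\mathcal L$ with probability at least $1/(1+2N_k)$.

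Call $k\in\mathcal I$ *good* if the following three conditions hold:

- $N_k\le M$;
- the union of the curves of scale $k$ and of their attached loops that are not large is cut across $U_k$;
- the pool of scale $k$ has at most $M'$ loops.

Goodness is $\mathcal H$-measurable. Given the skeleton, these events are independent for different $k$. By Lemma 4.2 and scale invariance, we can choose $M'=M'(\eta)$ so that each $k$ with $N_k\le M$ is good with conditional probability at least $1-2\beta$. Hence
$$\mathbb P\big(\#\{k\in\mathcal I:N_k\le M,\ k\text{ not good}\}>\eta n/20\big)\le2^n(2\beta)^{\eta n/20}\le8^{-n}.\tag{4.3}$$

If $k$ is good and its whole pool comes from $\mathcal L$, then $X$ is cut across $U_k$, by (2.1). Given $\mathcal H$, the pools of the good scales have this property independently, each with probability at least $q=(1+2M)^{-M'}$.

Let $E'(x,n)$ be the union, over the five classes, of the events in (4.2) and (4.3). On $E(x,n)\setminus E'(x,n)$, some class has at least $\eta n/5$ hollow scales. At least $\eta n/10$ of these satisfy $N_k\le M$, so the class has at least $\eta n/20$ good scales. This proves (4.1), with $2^{-2\kappa}=(1-q)^{\eta/20}$.

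*Conclusion.* Let $x$ range over the grid $2^{-n-3}\mathbb Z^2$. By (4.1), almost surely none of the events $E'(x,n)$ occurs for large $n$.

Condition on $A$ and fix $K$. For large $n$, the points of $K$ have at most $2^{\kappa n}$ nearest grid points in total. By (4.1) and the Borel–Cantelli lemma, for large $n$ the event $E(x,n)$ fails at all of these grid points. This holds for every $k_0$.

On the other hand, suppose that $y\in K\cap\mathbb D\cap Z_r$ is $\eta$-porous for $\mathbb D\setminus A$. Choose $k_0$ with $2^{5-k_0}<\min(r,1-|y|)$. Then, for infinitely many $n$, the event $E(x,n)$ occurs at the grid point $x$ nearest to $y$. So there is no such $y$. $\square$

## 5. Barriers and tightness

Fix one of the two metrics, and fix $\theta\in(0,3/8)$. Write
$$\ell(i,j)=\mathsf d_{i,j}(S_i,S_j),\qquad L_n=\max_{i\le j\le n}\ell(i,j),\qquad\omega_n(h)=\frac1{a_n}\max_{i\le j\le n,\ j-i\le hn}\ell(i,j).$$

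Adding edges decreases both metrics, so $\ell(i,k)\le\ell(i,j)+\ell(j,k)$. In particular $a_n=\mathbb EL_n$ is nondecreasing and subadditive. This gives the upper bound in Theorem 1.1(i). Each time counted in Fact 2.1(ii) gives an edge that separates $S_0$ from $S_n$, so
$$a_n\ge n^{3/8-o(1)}.\tag{5.1}$$

We have $L_{m+1}\le L_m+1$ and $\mathbb P(L_n>2a_n)\le1/2$. Restarting the walk each time $L$ exceeds $2a_n$, we obtain
$$\mathbb P(L_n>3ka_n)\le2^{-k},\qquad k\ge1.\tag{5.2}$$

Call $n$ *$\Lambda$-regular* if $a_m\le\Lambda(m/n)^\theta a_n$ for all $m\le n$. Applying (5.2) to consecutive blocks of length $hn$ shows that, for such $n$,
$$\mathbb E\,\omega_n(h)\le C\Lambda h^\theta\log(2/h),\qquad0<h\le1.\tag{5.3}$$

### 5.1. Barriers

For a function $f$ on the vertices of a graph, put $\|f\|=\max_e|\nabla f(e)|$ in the case of the graph distance, and $\|f\|=\sum_e|\nabla f(e)|^2$ in the case of the resistance. In both cases the distance between two sets of vertices is
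$$\mathsf d(E,E')=1/\inf\{\|f\|:f=0\text{ on }E,\ f=1\text{ on }E'\}.$$

We shall use the following remark:
$$\text{if $E$ and $E'$ are within }\tfrac14\mathsf d(x,y)\text{ of $x$ and $y$ respectively, then }\mathsf d(E,E')\ge\tfrac14\mathsf d(x,y).\tag{5.4}$$
For the graph distance this is the triangle inequality. For the resistance, let $f$ be the potential with $f(x)=0$ and $f(y)=1$. It satisfies $f(z)\le\mathsf d(z,x)/\mathsf d(x,y)$, and symmetrically for $1-f$. So the function $2f-\frac12$, truncated to $[0,1]$, is a competitor.

For a path $w$ and an interval $I=[a,b]$, let $w_I(t)=|I|^{-1/2}(w(a+t|I|)-w(a))$ for $t\in[0,1]$. For $\varepsilon,\sigma\in(0,1/2)$, let $\mathcal W(\varepsilon,\sigma)$ be the closed set of paths $w$ on $[0,1]$, started at $0$, such that
$$|w|\le1/\varepsilon,\qquad\operatorname{Re}w\ge\varepsilon\ \text{ on }[\sigma,1],\qquad\operatorname{Re}w\le\operatorname{Re}w(1)-\varepsilon\ \text{ on }[0,1-\sigma].$$

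**Definition 5.1.** Let $I=[a,b]$, $a'=a+\sigma|I|$ and $b'=b-\sigma|I|$.

(i) The interval $I$ is a *barrier of strength $h$* if $\sqrt2\,S_I\in\mathcal W(\varepsilon,\sigma)$ and $\mathsf d_{a,b}(S[a,a'],S[b',b])\ge h$.

(ii) For a path $w$, the interval $I$ is *protected in* $[u,v]\supset I$ if $w[u,a]\cap w[a',v]=\emptyset$ and $w[u,b']\cap w[b,v]=\emptyset$.

If a barrier is protected in $[0,n]$, its optimal function extends to $\mathcal R_{0,n}$, by $0$ before the barrier and by $1$ after it. The gradient of the extension vanishes on every edge that is used outside the barrier. Averaging these functions, we see that
$$\text{$J$ non-overlapping barriers of strength $h$, protected in $[0,n]$, force }\ell(0,n)\ge Jh.\tag{5.5}$$

**Lemma 5.2.** *For each $\Lambda$ there are $\varepsilon,\sigma\in(0,1/2)$ with the following property. For every large $\Lambda$-regular $n$ there is an integer $m(n)\in[\varepsilon n,n]$ such that $[0,m(n)]$ is a barrier of strength $\varepsilon a_n$ with probability at least $\varepsilon$.*

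*Proof.* By (5.2) and the Paley–Zygmund inequality, $\mathbb P(L_n\ge a_n/2)\ge5c_0$ for an absolute constant $c_0>0$. Couple $B^n$ with a Brownian motion $B$ so that their uniform distance tends to $0$ in probability.

By (5.3), choose $h$ with $\mathbb P(\omega_n(3h)>1/8)\le c_0$. Call an interval a *traverse* if the minimum and the maximum of $\operatorname{Re}B$ on it are attained only at its two ends.

Given $s<t$, start from the time at which $\operatorname{Re}B$ is largest on $[s,t]$. Pass to the time of the minimum over the remaining interval up to $t$, then to the time of the next maximum, and so on. Do the same towards $s$. Almost surely this divides $(s,t)$ into traverses that accumulate only at $s$ and $t$.

So there is an integer $L$ such that, with probability at least $1-c_0$, each interval with endpoints in $h\mathbb Z\cap[0,1]$ consists of at most $L$ traverses and two end pieces of length at most $h$. By subadditivity, with probability at least $3c_0$ one of these finitely many traverses $[s',t']$ satisfies
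$$\ell(ns',nt')\ge a_n/(4L).$$

Next choose $\sigma$ with $\mathbb P(\omega_n(2\sigma)>1/(32L))\le c_0$. Outside this event, take $u\in[s',s'+\sigma]$ and $v\in[t'-\sigma,t']$ with $u<v$. Then $\ell(nu,nv)\ge a_n/(8L)$. By (5.4), the interval $[nu,nv]$ satisfies the distance condition for a barrier of strength $a_n/(32L)$.

If $u$ and $v$ are close enough to the ends of a traverse, then $B_{[u,v]}$ or its negative belongs to $\mathcal W(2\varepsilon,\sigma)$ for some $\varepsilon>0$. So we can fix $\varepsilon$ and a finite grid such that, with probability at least $1-c_0$, each of the traverses considered contains grid points $u,v$ with all these properties and with $v-u\ge2\varepsilon$.

All these choices depend only on $\Lambda$. Since the grid is finite, some deterministic pair $(u,v)$ works with probability bounded below. We conclude by the symmetry and the stationary increments of $S$, after decreasing $\varepsilon$. $\square$

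**Lemma 5.3.** *For fixed $\varepsilon$ there are numbers $p_K=K^{-5/8+o(1)}$ with the following property. Let $|z|\le1/\varepsilon$ and $\operatorname{Re}z\ge2\varepsilon$. Run independent Brownian motions from $0$ and from $z$ for time $K$. With probability at least $p_K$, they are disjoint and they respectively avoid*
$$H^-=\{|x|\le1/\varepsilon,\ \operatorname{Re}x\ge\varepsilon\},\qquad H^+=\{|x|\le1/\varepsilon,\ \operatorname{Re}x\le\operatorname{Re}z-\varepsilon\}.$$

*Proof.* Let $r=4/\varepsilon$ and $R=\sqrt K\log K$. The probability of reaching $\mathcal C(0,R)$ before time $K$ decays faster than any power of $K$, so we may run both paths until they reach this circle. Their final crossings of $\{r<|x|<R\}$ have densities bounded below with respect to uniform crossings.

Fix $\eta>0$ and let $\delta=R^{-\eta}$. Follow two uniform crossings from the outside inwards. Until they reach $\mathcal C(0,2r)$, they are disjoint with probability $R^{-5/4+o(1)}$. Given these portions, the probability that one of them comes within $\delta$ of the inner endpoint of the other is $O(\delta)$.

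By Fact 2.1, it follows that with probability at least $R^{-5/4+o(1)}$ the two final crossings are disjoint and each stays at distance $\delta$ from the inner endpoint of the other. Call these endpoints $x^-$ and $x^+$.

On this event choose disjoint domains $\Omega^\pm\subset\mathcal B(0,r)\cup\mathcal B(x^\pm,\delta/3)$ that avoid $H^\pm$, as follows. The domain $\Omega^-$ is a tube that goes left from $0$, and $\Omega^+$ is a tube that goes right from $z$. Outside $\mathcal B(0,2/\varepsilon)$ they turn towards $x^-$ and $x^+$, and they narrow linearly to end in the discs $\mathcal B(x^\pm,\delta/3)$. A Harnack chain of length $O(\log(1/\delta))$ shows that the Green function of each tube between its two ends is at least $c\delta^C$.

Given the final crossings, the earlier parts of the paths are independent Brownian motions in $\mathcal B(0,R)$ conditioned to hit $x^\pm$. The probability that such a path stays in $\Omega^\pm$ is the ratio of the Green functions of $\Omega^\pm$ and of $\mathcal B(0,R)$; see [AHS, Lemma 2.2]. This ratio is at least $c\delta^C/\log R$. Since $\eta$ is arbitrary, the lemma follows. $\square$

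### 5.2. Proof of Theorem 1.1(i) and (ii)

An integer $n$ is $1$-regular exactly when $a_nn^{-\theta}$ is a record value. By (5.1) there are infinitely many such $n$.

Let $n$ be one of them. Take $\varepsilon$, $\sigma$ and $m=m(n)$ from Lemma 5.2 with $\Lambda=1$, and divide $[0,Km]$ into $K$ blocks of length $m$. Each block is a barrier of strength $\varepsilon a_n$ with probability at least $\varepsilon$.

Given the increments in a block, the walks leaving its two ends are independent. The event of Lemma 5.3 is open, and it implies that the block is protected. By Donsker's theorem, for fixed $K$ and large $n$, a barrier is therefore protected with conditional probability at least $p_K/2$. By (5.5),
$$a_{Kn}\ge a_{Km}\ge\tfrac12\varepsilon^2Kp_K\,a_n.$$

Since $\theta<3/8$, we can fix $K$ with $\frac12\varepsilon^2Kp_K>K^\theta$. Then every large record $n$ is followed by another record in $(n,Kn]$.

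So there is $K'$ such that, for every $n$, the last record $n'\le n$ satisfies $n\le K'n'$. For all $m\le n$ we get
$$a_mm^{-\theta}\le a_{n'}(n')^{-\theta}\le(K')^\theta a_nn^{-\theta}.$$
This proves (i), and shows that all integers are $\Lambda$-regular for a single $\Lambda$. At grid times,
$$|D^n(s,t)-D^n(s',t')|\le\omega_n(|s-s'|)+\omega_n(|t-t'|).$$
So (ii) follows from (5.3). $\square$

## 6. The limiting metrics and diffusions

### 6.1. Barriers accumulate at cut times

Fix $\varepsilon$ and $\sigma$. For $k\ge0$, let $h_k\in[\varepsilon2^{-k},2^{-k}]$, and let $G_k\subset\mathcal W(\varepsilon,\sigma)$ be a Borel set of Wiener measure at least $\varepsilon/2$. A *block of generation $k$* is an interval $I=[ih_k,(i+1)h_k]$. It is *favourable* for a path $w$ if $w_I\in G_k$.

**Lemma 6.1.** *Almost surely, whenever $t$ is a cut time of $B[t-h,t+h]$, there are rationals $u,v$ with $t-h<u<t<v<t+h$ and the following property. Every neighbourhood of $t$ contains infinitely many disjoint favourable blocks that are protected in $[u,v]$.*

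*Proof.* We first treat the excursion $W$. Let $\tau$ and $g$ be as in Fact 2.2, and condition on $W[0,\tau]$. For small $r$, let $T$ be the first time after $\tau$ at which $\operatorname{Im}g(W)=r$. Put
$$\zeta=g(W_T)+ir/2,\qquad z=g^{-1}(\zeta),\qquad\varsigma=r|(g^{-1})'(\zeta)|.$$
Then $\varsigma\to0$ a.s. as $r\to0$. The map $x\mapsto(g^{-1}(\zeta+rx)-z)/\varsigma$ is univalent on $\mathcal B(0,3/2)$ and has derivative of modulus $1$ at $0$. So it belongs to a fixed compact family.

Choose $k$ such that $2^{-k}$ is within a factor $2$ of $(c_1\varepsilon\varsigma)^2$, where $c_1$ is a small absolute constant. Let $I$ be the first block of generation $k$ that starts after $T+\varsigma^2$. Consider the following four requirements.

1. From time $T$ to the start of $I$, the path follows a thin tube in $\{\operatorname{Im}g<7r/4\}$ which arrives at $z$ horizontally from the left.
2. The block $I$ is favourable. By the choice of $c_1$, the set $W(I)$ then lies in $\{|\operatorname{Im}g-3r/2|<r/10\}$.
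3. The path then leaves horizontally to the right, and follows a thin tube in $\{\operatorname{Im}g>r\}$, disjoint from the first one, until $\operatorname{Im}g=2r$.
4. After that, $\operatorname{Im}g(W)$ stays above $7r/4$.

The tubes can be taken inside $g^{-1}(\mathcal B(\zeta,r))$, with width a fixed multiple of $\varsigma$. In that region $W$ is the $h$-transform of Brownian motion by $\operatorname{Im}g$, which varies by a bounded factor. So the first three requirements hold with probability bounded below. The fourth has conditional probability $1/8$. By the definition of $\mathcal W(\varepsilon,\sigma)$, the four together imply that $I$ is protected in $[0,\infty)$.

Letting $r\to0$, we find that with positive conditional probability there are favourable protected blocks in $(\tau,\tau+h)$ for every $h>0$. Now $W(\tau,\infty)$ misses $W[0,\tau]$, and $W[\tau+h,\infty)$ stays away from $W_\tau$. So this event belongs to the germ $\sigma$-field of the excursion $g(W_{\tau+\cdot})$. By Blumenthal's law it has probability $1$.

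Apply this to the first cut time after each rational. We obtain that every neighbourhood of every cut time of $W$ contains infinitely many disjoint favourable protected blocks.

We now pass to $B$. Call a quadruple of rationals $0<u<u'<v'<v$ *free* if there are disjoint curves from $B_u$ and from $B_v$ to infinity, the first missing $B[u',v]$ and the second missing $B[u,v']$.

The increments of $W$ on $[u,v]$ have a law equivalent to that of the increments of $B$. Given these increments, if the quadruple is free, then with positive probability $W[0,u]$ misses $W[u',\infty)$ and $W[v,\infty)$ misses $W[0,v']$. It suffices that the two outer parts of $W$ follow the two curves. On that event, every cut time of $W[u,v]$ in $(u',v')$ is a cut time of $W$. So the conclusion holds a.s. for the cut times of $B[u,v]$ in $(u',v')$, for every free quadruple.

Finally, let $t$ be a cut time of $B[t-h,t+h]$. Follow the path backwards and forwards from $t$ until it first leaves a small disc centred at $B_t$. The outward radial rays from the two exit points are disjoint, and they meet this piece of path only at its ends. A small perturbation gives a free quadruple with $u'<t<v'$. $\square$

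### 6.2. Proof of Theorem 1.1(iii)

All integers are $\Lambda$-regular, so Lemma 5.2 applies at every large scale with the same $\varepsilon$ and $\sigma$. Put $m_k=m(2^{-k}n)$. Let $\chi^n_{k,i}$ be the indicator that $[im_k,(i+1)m_k]$ is a barrier of strength $\varepsilon a_{2^{-k}n}$. By part (i), this strength is at least $\varepsilon2^{-k-2}a_n$.

We pass to a further subsequence and use Skorokhod's representation. We may then assume that $m_k/n\to h_k$ for all $k$, and that $B^n$, $D^n$ and all the $\chi^n_{k,i}$ converge a.s. A block is *marked* if the limit of its indicator is $1$. A marked block $I$ satisfies $B_I\in\mathcal W(\varepsilon,\sigma)$, and each block is marked with probability at least $\varepsilon$.

The increments of $S$ are independent. Hence, given $B$, the marks of disjoint blocks are independent, and a block $I$ of generation $k$ is marked with a probability $q_k(B_I)$. The set
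$$G_k=\{w\in\mathcal W(\varepsilon,\sigma):q_k(w)\ge\varepsilon/2\}$$
has Wiener measure at least $\varepsilon/2$. Apply Lemma 6.1 with these sets, and then the second Borel–Cantelli lemma given $B$, for each pair of rational intervals. This shows that the blocks in Lemma 6.1 can be taken to be marked.

*Distinct points are at positive distance.* Let $B_s\ne B_t$, and take $P$ and $Q$ from Proposition 1.3. If a point of $P\cap Q$ is isolated in one of the two sets, remove it from that set. By Lemma 2.3, the path now meets $P\cap Q$ only at finitely many times $t_1<\dots<t_N$. Each point $B_{t_j}$ is visited once, and the path changes sides at each $t_j$. In particular each $t_j$ is a cut time of a short piece of the path, and an odd number of the $t_j$ lie between $s$ and $t$.

Lemma 6.1 gives disjoint intervals $[u_j,v_j]$ around the $t_j$ which contain neither $s$ nor $t$. Choose $h>0$ such that $B[t_j-h,t_j+h]$ misses $B([0,1]\setminus(u_j,v_j))$ for every $j$. Then choose a marked block $I_j\subset(t_j-h,t_j+h)$ that is protected in $[u_j,v_j]$.

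Removing the interiors of the $I_j$ from $[0,1]$ leaves $N+1$ closed intervals. Colour them $0$ and $1$ alternately, so that $s$ and $t$ have different colours. Intervals of different colours have disjoint images under $B$. For two times at distance more than $h$ from all the $t_j$, this holds because their images lie on different sides of the cut. If one of the times is within $h$ of some $t_j$, it follows from the choice of $h$ and the protection of $I_j$.

In the same way, the sets $B(I_j)$ are pairwise disjoint and each $I_j$ is protected in $[0,1]$. All these statements say that certain compact sets are disjoint, so they remain true for $B^n$ when $n$ is large.

We can therefore define a function $f$ on $\mathcal R_{0,n}$ as follows. On the coloured pieces it equals the colour. On the $j$-th barrier it equals the optimal function of that barrier, or one minus it. If $I_j$ has generation $k_j$, then
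$$\|f\|\le\frac{1}{\varepsilon a_n}\sum_{j\le N}2^{k_j+2}.$$
Since $|f(S_{ns})-f(S_{nt})|=1$, we conclude that
$$D(s,t)\ge\varepsilon\Big/\sum_{j\le N}2^{k_j+2}>0.$$

*Equal points are at distance zero.* Let $I$ and $J$ be disjoint closed intervals with rational endpoints, with $I$ before $J$. Suppose that $B$ hits $B(I)$ at a time interior to $J$, and let $T$ be the first time in $J$ at which it hits $B(I)$.

By scaling and Blumenthal's law, immediately after $T$ the path surrounds $B_T$ by arbitrarily small loops that close up by crossing a square first horizontally and then vertically. Such a loop persists under small uniform perturbations, and a small enough one separates $B_T$ from another point of $B(I)$. So $B^n(I)$ and $B^n(J)$ meet for large $n$, and the two pieces of walk share a vertex.

If $B_s=B_t$, apply this to arbitrarily short intervals around $s$ and $t$. Since $D$ is continuous, $D(s,t)=0$. This proves (1.1).

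*Topology and convergence.* By (1.1), $D$ is a metric on $X$. The Euclidean topology on $X$ is the quotient topology from $[0,1]$, so the identity map from $X$ to $(X,D)$ is continuous. By compactness it is a homeomorphism.

The correspondence that pairs $S_{nt}$ with $B_t$ has distortion tending to $0$. By [DE], the number of vertices of $\mathcal R_{0,nt}$, divided by $\pi n/\log n$, tends to $t$ in probability. So the uniform measure on the rescaled first-visit times converges to Lebesgue measure on $[0,1]$. This gives the Gromov–Hausdorff–Prokhorov convergence.

A compact Gromov–Hausdorff limit of graphs with vanishing edge lengths is geodesic. For the resistance, take finitely many distinct points of $X$, and reduce each rescaled network to the corresponding vertices. The pairwise resistances are bounded below, so the conductances of the reduced networks are bounded. Any limit of these networks has effective resistance $D$. Hence $D$ is a resistance metric in the sense of [K]. $\square$

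### 6.3. Proof of Theorem 1.2

Let $\pi_m$ be the probability that some edge at the origin has not been used by time $m$. By recurrence, $\pi_m\to0$. The Markov property at first visits then shows that the expected number of vertices of $\mathcal R_{0,n}$ of degree less than $4$ is $o(n/\log n)$.

So the convergence in Theorem 1.1(iii) also holds for the degree measure divided by $4\pi n/\log n$. It holds jointly with the convergence of the roots and of the embeddings in the plane.

We now use Croydon's theorem [C2, Theorem 1.2 and Section 7]. It applies to compact resistance metric spaces equipped with a finite measure of full support, a root and a continuous map into the plane. It states that if such spaces converge in the spatial Gromov–Hausdorff–Prokhorov sense to a space of the same kind, then the images of the associated Markov processes, started at the roots, converge in law in the Skorokhod topology.

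In our case the approximating process is the walk on $\mathcal R_{0,n}$ with jump rate $b_n$. By the law of large numbers it can be replaced by $Y^n_{b_nt}$. The limit $Y$ is the $\mu$-symmetric Hunt process associated with $(X,D,\mu)$. Its paths are continuous, because the Euclidean sizes of the jumps tend to $0$ and $D$ induces the Euclidean topology. Its mean commute time between $x$ and $y$ is $D(x,y)\mu(X)=D(x,y)$; see [K] and [C2].

Finally, the $1$-potential density $u$ of $Y$ is the reproducing kernel of the resistance form plus the squared $L^2(\mu)$ norm. So
$$u(x,x)+u(y,y)-2u(x,y)\le D(x,y).$$
By (5.3), the map $t\mapsto B_t$ is a.s. Hölder continuous into $(X,D)$. The covering numbers of $(X,D)$ therefore grow polynomially. By Dudley's criterion, the Gaussian process with covariance $u$ has a continuous version. By the theorem of Marcus and Rosen [MR], this is equivalent to the joint continuity of the local times of $Y$. $\square$

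## 7. Further discussions

### 7.1. Uniqueness

We expect $(B^n,D^n)$ to converge along the whole sequence, and $D$ to be a function of $B$. Neither is proved here, and we do not show that $\log a_n/\log n$ converges.

The usual route to uniqueness compares two limits on annuli of bounded complexity around every point. The points of Theorem A have no such annuli at small scales. Proposition 1.3 shows that these points do not create short circuits, but it does not say how much length or energy they carry.

### 7.2. Other speed measures

A compact resistance metric space supports a symmetric process for every finite measure of full support [K]. Since $Y$ has continuous local times at all points of $X$, it can be time-changed by any such measure. This applies in particular to measures on thick points like those of Theorem A, and gives diffusions that spend almost all their time at points of infinite multiplicity of $B$. Their spectral dimensions are not known.
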